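\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newenvironment{dfn}{\medskip\refstepcounter{thm}\noindent{\bf Definition \thethm\ }}{\medskip}
\newenvironment{proof}[1][Proof]{\medskip\noindent{\it #1}:\ }{\hfill$\square$\medskip}
\newenvironment{note}[1][Note]{\begin{trivlist}\item[\hskip\labelsep{\bfseries #1}]}{\end{trivlist}}
\def\eq#1{{\rm(\ref{#1})}}
\def\R{{\mathbb R}}\def\C{{\mathbb C}}\def\Z{{\mathbb Z}}\def\H{{\mathbb H}}
\def\GG{{\rm G}_2}\def\SO{{\rm SO}}\def\SU{{\rm SU}}\def\II{{\rm II}}
\def\T{{\mathcal T}}\def\w{\wedge}
\def\Re{\mathop{\rm Re}\nolimits}\def\Im{\mathop{\rm Im}\nolimits}
\def\supp{\mathop{\rm supp}\nolimits}\def\dist{\mathop{\rm dist}\nolimits}

\begin{document}
\title{Closed Coassociative 4-folds with Prescribed Conical Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
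\maketitle

\section{Introduction}

The subject of this paper is the \emph{existence} of closed coassociative 4-folds with \emph{conical singularities}. With a $\GG$ analogue of the SYZ conjecture in mind, Lotay \cite{LotayCS} developed their deformation theory for arbitrary cones, following Joyce's work on special Lagrangians \cite{Joyce5}. That theory does not say which cones occur. Examples in compact $\GG$ manifolds were found by Lotay \cite{LotayStab}, and arise as singular fibres in the fibrations of Englebert \cite{Englebert}. To our knowledge the cones in all such examples are complex, and even the Lawson--Osserman cone \cite{LO} was not known to occur. In neighbouring problems general cones have been realised either by altering the ambient metric, as in Zhang \cite{Zhang}, or by allowing a boundary, as in the special Lagrangian bridge principle of Dimler and Gaia \cite{DG}, who ask for global examples.

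We show that every cone occurs, and in one fixed compact $\GG$ manifold: the flat torus $T^7=\R^7/\Z^7$.

\begin{thm}\label{cones}
Let $C_1,\ldots,C_s$ be coassociative cones in $\R^7$ with compact embedded links, and let $x_1,\ldots,x_s\in T^7$ be distinct. There is a closed coassociative 4-fold in $T^7$ which has a conical singularity with cone $C_i$ at each $x_i$, has no other sheet through these points, and is smoothly immersed everywhere else.
\end{thm}

This is a special case of a \emph{Runge theorem}, Theorem \ref{main}. It states that any compact piece with boundary of a coassociative 4-fold, nonsingular or with conical singularities, is a smooth limit of pieces of closed coassociative 4-folds in $T^7$ with exactly the same singularities. We assume nothing about the topology of the piece, the stability of the cones or the obstruction spaces of \cite{LotayCS}.

After the definitions in Section \ref{defns}, we prove in $\S$\ref{operator} a perturbation result whose constants do not depend on the global geometry. It combines integral and local estimates in the manner of Joyce \cite{Joyce3}. Section \ref{necks} joins two transverse coassociative 4-folds by a circle of Lawlor necks. We recall this idea from announcements of work by Kapouleas and Lotay, but know no written account, so we prove what we need.

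In Section \ref{correct} we show that a closed, approximately coassociative 4-fold can be made coassociative by attaching many auxiliary closed 4-folds along small circles. The sizes of the necks absorb the error. This is inspired by the grafting method of Taubes \cite{Taubes}, which underlies the Runge theorems of Donaldson \cite{Donaldson} for instantons and of Gournay \cite{Gournay} for pseudoholomorphic curves.

The approximate solutions are built in $\S$\ref{extend} and $\S$\ref{cobord}. The first of these sections closes up a nonsingular piece, by cutting and regluing flat tori. The second shows that the link of a cone bounds, using a spiral in the spirit of Nash \cite{Nash} and the cobordism theory of immersions. The use of sheets running backwards was suggested by the wrinkles of Eliashberg and Mishachev \cite{EM}. The final section assembles the proof.

\begin{note}[Notes]\begin{itemize}\item[]
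\item[(a)] Our 4-folds are immersed and need not be connected. We do not prove that self-intersections can be avoided, and we do not treat ambient manifolds with holonomy equal to $\GG$.
\item[(b)] An estimate $O(r^p)$ includes the estimates $O(r^{p-j})$ for the $j$th derivatives. The letters $c,C$ denote positive constants which may change from line to line.
\end{itemize}\end{note}

\section{Coassociative 4-folds}\label{defns}

\subsection{The $\GG$ 3-form}

On $\R^7$ and $T^7$ we use the 3-form
$$\varphi=d{\bf x}_{123}+d{\bf x}_{145}+d{\bf x}_{167}+d{\bf x}_{246}-d{\bf x}_{257}-d{\bf x}_{347}-d{\bf x}_{356}.$$
On $\R^7$ it has the primitive $\lambda=\frac13{\bf x}\cdot\varphi$. An immersion $F$ of an oriented 4-manifold is \emph{coassociative} if $F^*\varphi=0$ and $F^*(*\varphi)>0$. We need the following standard facts \cite{HarLaw,McLean}.
\begin{itemize}
\item[(a)] $\GG$ acts simply transitively on orthonormal triples on which $\varphi$ vanishes. It acts transitively on coassociative planes $\Pi$, with stabilizer $\SO(4)$. The map $v\mapsto(v\cdot\varphi)|_\Pi$ is an isomorphism $\Pi^\perp\to\Lambda^2_+\Pi^*$.
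\item[(b)] Let $E$ be a 2-plane with oriented orthonormal basis $e_1,e_2$, and put $\nu_E=e_1\times e_2$. Then $\nu_E^\perp\cong\C^3$, with $\varphi$ restricting to the real part of the complex volume form $\Omega$, and $E$ is a complex line. Let $\H_E\cong\C^2$ be its orthogonal complement in $\nu_E^\perp$. The coassociative planes containing $E$ are the sums of $E$ with complex lines in $\H_E$.
\end{itemize}
Rational matrices are dense in $\GG$ and in $\SU(3)\subseteq\SO(6)$, by real approximation for connected algebraic groups \cite[Theorem 7.7]{PR}. In particular, planes covering closed tori in $T^7$ are dense among coassociative planes.

For any map $G$ into $T^7$ and any $\R^7$-valued function $v$, the homotopy formula gives
\begin{equation}\label{homotopy}
(G+v)^*\varphi=G^*\varphi+d\big(J_G(v)+H_G(v)\big).
\end{equation}
Here $J_G(v)=\varphi(v,dG\,\cdot\,,dG\,\cdot\,)$, and $H_G(v)$ is a universal linear combination of the 2-forms $\varphi(v,dv,dG)$ and $\varphi(v,dv,dv)$. Note that $dJ_G(v)$ and $dH_G(v)$ involve only first derivatives of $G$ and $v$. For maps into $\R^7$, the form $J_G(v)+H_G(v)$ differs from $(G+v)^*\lambda-G^*\lambda$ by an exact form.

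\subsection{Conical singularities}

The following is the immersed version of the definition in \cite{LotayCS}.

\begin{dfn}\label{csdfn}
A \emph{CS coassociative 4-fold} with rate $\mu>1$ is a continuous map $F:N\to T^7$ from a Hausdorff space with finitely many \emph{singular points} $x_i$, such that:
\begin{itemize}
\item[(a)] the complement $\hat N$ of the $x_i$ is an oriented 4-manifold, possibly with boundary, on which $F$ is a coassociative immersion;
\item[(b)] $x_i$ has a punctured neighbourhood $(0,\epsilon)\times L_i$, where $L_i\subseteq\mathcal S^6$ is a closed embedded 3-manifold, on which $F(r,y)=F(x_i)+ry+O(r^\mu)$;
\item[(c)] $F^{-1}(F(x_i))=\{x_i\}$.
\end{itemize}
The cone over $L_i$ is the \emph{cone} at $x_i$. We write $\rho$ for a positive function on $\hat N$ equal to $r$ near each $x_i$ and to $1$ outside small neighbourhoods of these points.

We call $N$ \emph{closed} if it is compact without boundary. We call it a \emph{domain} if it is compact, lies in the interior of a larger CS coassociative 4-fold, and each component of $\hat N$ has nonempty boundary. There may be no singular points.
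\end{dfn}

\section{The operator $d$ on self-dual forms}\label{operator}

\begin{lem}\label{Tlem}
On any oriented Riemannian 4-manifold $X$ there is a linear map $\T:L^2(\Lambda^2)\to L^2(\Lambda^2_+)$, of norm at most $2$, such that $\psi-\T\psi$ is closed. If $X$ has no nonzero closed anti-self-dual $L^2$ forms, then $\psi-\T\psi$ is exact.
\end{lem}

\begin{proof}
Let $B$ be the $L^2$ closure of the differentials of compactly supported 1-forms. Elements $b\in B$ are exact, as they have zero periods, and $\|b^+\|=\|b^-\|$ by Stokes' Theorem. Thus $\{b^-:b\in B\}$ is closed in $L^2(\Lambda^2_-)$. Its orthogonal complement consists of closed forms. Write $\psi^-=b^-+h$ accordingly and put $\T\psi=\psi-b-h=\psi^+-b^+$.
\end{proof}

Fix the H\"older exponent $a=\frac18$. For a tensor $\xi$, let $|\xi|_{j,t}(y)$ be its $C^{j,a}$ norm on the intrinsic ball $B(y,t)$, with each term of order $i$ multiplied by $t^i$. For a 2-form $\psi$ put
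$$[\psi]_t=|\psi|_{0,t}+t|d\psi|_{0,t}.$$
An immersion has \emph{bounded geometry at scale $t$} if its second fundamental form satisfies $t^{1+j}|\nabla^j\II|\leq1$ for $j\leq3$.

Let $F$ be such an immersion, with $F^*(*\varphi)>0$ and $F^*\varphi$ small. Its tangent planes are within $C|F^*\varphi|$ of coassociative ones. So there is an isomorphism $u$ from $\Lambda^2_+$ to the normal bundle with $J_F(u\alpha)^+=\alpha$. Given a second map $G$ of class $C^{1,a}$, which is $F$ unless we say otherwise, \eq{homotopy} becomes
\begin{equation}\label{Qeq}
(G+u\alpha)^*\varphi=G^*\varphi+d\big(\alpha+Q(\alpha)\big),\quad Q(\alpha)=J_G(u\alpha)-\alpha+H_G(u\alpha).
\end{equation}
Suppose $|F^*\varphi|_{1,t}+|dG-dF|_{0,t}\leq\eta$ and $|\alpha|_{1,t},|\alpha'|_{1,t}\leq\eta t$, with $\eta$ small. The explicit form of $Q$ gives
\begin{equation}\label{Qest}
\begin{split}
[Q(\alpha)-Q(\alpha')]_t&\leq C\eta|\alpha-\alpha'|_{1,t},\\
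|Q(\alpha)-Q(\alpha')|&\leq C\eta|\alpha-\alpha'|+Ct^{-1}(|\alpha|+|\alpha'|)|\alpha-\alpha'|_{1,t}.
\end{split}
\end{equation}

\begin{prop}\label{perturb}
There are absolute constants $\eta_0,C$ with the following property. Let $X$ be an oriented Riemannian 4-manifold. Let $\chi:X\to[0,1]$ be smooth with $|\chi|_{1,t}\leq2$, and suppose that the $3t$-neighbourhood $U$ of $\supp\chi$ is relatively compact. Let $F,G:U\to T^7$ be as above, with $F$ isometric, and let $e$ be a 2-form on $U$ such that
$$t^{-3}\|e\|_{L^2}+\sup_{\supp\chi}\big(t^{-1}[e]_t+|F^*\varphi|_{1,t}+|dG-dF|_{0,t}\big)\leq\eta\leq\eta_0.$$
Then $\alpha=-\T\big(\chi(e+Q(\alpha))\big)$ has a unique solution with
\begin{equation}\label{alphanorm}
t^{-3}\|\alpha\|_{L^2}+t^{-1}\sup_{\supp\chi}|\alpha|_{1,t}\leq C\eta.
\end{equation}
In particular $e+\alpha+Q(\alpha)$ is closed on any open set where $\chi=1$.
\end{prop}

\begin{proof}
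The symbol of $d$ on $\Lambda^2_+$ is injective and $d\T\psi=d\psi$. For $\psi$ supported in $\supp\chi$, the interior Schauder estimate therefore gives
$$|\T\psi|_{1,t}\leq C\big(\sup[\psi]_t+t^{-2}\|\psi\|_{L^2}\big)$$
on $\supp\chi$. By this, Lemma \ref{Tlem} and \eq{Qest}, the right-hand side of the equation preserves the ball \eq{alphanorm} and has Lipschitz constant $O(\eta)$ on it. It is thus a contraction.
\end{proof}

\begin{note}
The solution depends continuously on the data, including the metric. By elliptic regularity \cite{Morrey}, higher derivative bounds on the data give corresponding bounds on $\alpha$, and coassociative immersions of class $C^{1,a}$ are smooth.
\end{note}

\section{Necks}\label{necks}

\subsection{Lawlor necks}

Write $\R^7=\R\oplus\C^3$, with complex coordinates chosen so that $\varphi=ds\w\omega+\Im\Omega$. For a positive definite symmetric $3\times3$ matrix $b$, put
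$$\theta(y)=\int_{-\infty}^y\frac{|v|\,(b+v^2)^{-1}\,dv}{\sqrt{\det(1+v^2b^{-1})-1}}\,,\qquad\Theta=\theta(\infty),\qquad q=\frac{4\pi}3\sqrt{\det b}.$$
The \emph{Lawlor neck} $\Lambda$ is the image of $\R\times\mathcal S^2$ under $(y,x)\mapsto e^{i\theta(y)}(b+y^2)^{1/2}x$. By \cite{Lawlor} (see also \cite{Joyce5}), it is special Lagrangian, so $\R\times\Lambda$ is coassociative, and it is asymptotic to $\R^3\cup e^{i\Theta}\R^3$. Moreover $b\mapsto(\Theta,q)$ is a bijection from diagonal $b$ to pairs with $q>0$ and $\Theta$ diagonal and positive definite of trace $\pi$.

The \emph{waist} $\{y=0\}$ is an ellipsoid in the associative plane $e^{i\Theta/2}\R^3$. The integral of any primitive of $\varphi$ over it is $q$, which we call the \emph{flux}. Dilation by $t$ multiplies the flux by $t^3$.

\begin{lem}
The matrix $b$ is a smooth function of $(\Theta,q)$.
\end{lem}

\begin{proof}
By ${\rm O}(3)$ equivariance it suffices to study $b\mapsto(\Theta,q)$ at a diagonal $b$. The quotients $(\Theta_j-\Theta_k)/(b_j-b_k)$, and their limits as $b_j\to b_k$, are strictly negative. So the map is bijective on all matrices, and its derivative is invertible on off-diagonal ones. The matrix $(\partial\Theta_j/\partial b_k)$ has positive off-diagonal entries and zero column sums, so has rank $2$. Its kernel is the scaling direction, along which $q$ varies.
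\end{proof}

\subsection{Gluing along a circle}

Near an oriented curve $\gamma$ in an oriented Riemannian 4-manifold, let $s$ be arclength and $r$ the distance to $\gamma$. Let $\varpi$ be the pull-back of the area form of $\mathcal S^2$, normalised to have integral $1$, under an oriented normal framing. Put $\omega_\gamma=\varpi+*\varpi$. This is $O(r^{-2})$, and is independent of the framing up to $O(r^{-1})$.

\begin{lem}\label{fluxlem}
If $\gamma$ is a null-homologous union of disjoint oriented circles in $X$, there is a closed self-dual form $\alpha_\gamma=\omega_\gamma+O(r^{-1})$ on $X\setminus\gamma$ which is in $L^2$ away from $\gamma$. These bounds depend only on the geometry near a chain bounding $\gamma$.
\end{lem}

\begin{proof}
Choose a closed form $\xi$ on $X\setminus\gamma$, supported near the chain and equal to $\varpi\pm ds\w d(4\pi r)^{-1}$ near $\gamma$. Choose the sign so that $\xi^-=O(r^{-1})$, which is in $L^2$. Put $\alpha_\gamma=\xi^++\T\xi^-$. As distributions $d\T\xi^-=d\xi^-=O(r^{-2})$. A left parametrix for $d$ on $\Lambda^2_+$ has kernel bounded by $C|x-y|^{-3}$, and $\int|x-y|^{-3}r(y)^{-2}dy\leq Cr(x)^{-1}$. Hence $|\T\xi^-|\leq Cr^{-1}$, and interior estimates control the derivatives.
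\end{proof}

Let $F:N\to T^7$ be a coassociative immersion which maps disjoint circles $\gamma_\pm\subseteq N$ diffeomorphically to one circle $\gamma$. Suppose that the two sheets $X_\pm$ are transverse along $\gamma$. In the normal space to $\gamma$ they give two transverse special Lagrangian planes, whose angles have sum $\pi$ or $2\pi$. After labelling the sheets suitably, the planes are $\R^3$ and $e^{i\Theta(s)}\R^3$ in smoothly varying coordinates, with $\Theta(s)$ as above. Let $\Lambda_s$ be the corresponding neck of flux $1$.

By its formula, each end of $\R\times\Lambda_s$ is the normal graph of $v_\pm+O(r^{-3})$ over a plane, with $v_\pm$ homogeneous of degree $-2$ and $J(v_\pm)=\omega_{\gamma_\pm}$. This last equation fixes orientations of $\gamma_+$ and $\gamma_-$. They induce opposite orientations on $\gamma$, since the neck is a cobordism between the two linking spheres. Let $N^\#$ be obtained by deleting tubes about $\gamma_\pm$ and inserting $\gamma\times[-1,1]\times\mathcal S^2$.

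\begin{prop}\label{neckprop}
Let $\alpha$ be a self-dual form on $N\setminus(\gamma_+\cup\gamma_-)$ which, on fixed tubes about $\gamma_\pm$, is closed and equal to $t^3(\omega_{\gamma_\pm}+O(r^{-1}))$. For small $t$ there are a map $G:N^\#\to T^7$ and a 2-form $e$, equal to $F+u\alpha$ and $Q(\alpha)$ where $r\geq4\sqrt t$, with the following properties on the glued tubes. The map $G$ is an immersion with bounded geometry at scale $ct$, lies within $Ct$ of $F(N)$, and
\begin{equation}\label{neckest}
G^*\varphi=de,\qquad\|e\|_{L^2}\leq Ct^{13/4},\qquad|e|_{2,ct}\leq Ct^2.
\end{equation}
The construction is continuous in $t$ and $\alpha$.
\end{prop}

\begin{proof}
Choose coordinates $(s,y)$, with $y=(y_-,y_+)\in\R^3\oplus\R^3$, in which $X_\mp=\{y_\pm=0\}$ and $(s,y_\pm)$ are orthonormal on $X_\pm$ along $\gamma$. Put $r=|y|$. Let $\lambda'$ be the primitive of $\varphi$ given by contracting $y$ radially to $0$. Let $\lambda_s$ be the corresponding primitive of the form obtained by freezing the coefficients of $\varphi$ at $(s,0)$. Both restrict to zero on $X_\pm$, and $\lambda'-\lambda_s=O(r^2)$.

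Consider the union of the necks $\{s\}\times t\Lambda_s$, on which $r\geq ct$. Its ends are graphs over $X_\pm$ of size $O(t^3r^{-2})$, and we parametrize them as such. They have the same leading terms as $F+u\alpha$. Where $r$ is comparable to $\sqrt t$ the two graphs differ by
$$O(t^3r^{-1}+t^4r^{-3}+t^6r^{-5})=O(t^3r^{-1}).$$
Define $G$ by interpolating between them over $\sqrt t\leq r\leq2\sqrt t$.

For fixed $s$, the restriction of $\lambda_s$ to $\R\times t\Lambda_s$ is closed. It equals $ds\w\xi_1+\xi_2$, where $\xi_1,\xi_2$ are closed forms on $t\Lambda_s$ of size $O(t^3r^{-2})$ and $\xi_2$ has period $t^3$. Apply Hodge theory on each sphere of $\R\times\mathcal S^2$, using $H^1(\mathcal S^2)=0$. This gives $\xi_2=t^3\varpi+d\beta$ on $t\Lambda_s$, with $\beta$ and $\partial_s\beta$ of size $O(t^3r^{-1})$. Now let $s$ vary, and put
$$e_0=G^*\lambda'-(ds\w\xi_1+t^3\varpi+d\beta).$$
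The bracket is closed, so $de_0=G^*\varphi$. We claim that $e_0=O(t^3r^{-1})$ for $r\leq4\sqrt t$. Indeed, $\lambda'-\lambda_s$ is $O(r^2)$ and vanishes on $X_\pm$, so on a graph of size $t^3r^{-2}$ it is $O(t^3r^{-1})$. The $s$-derivative of the parametrization is $O(t^3r^{-2})$ and is paired with $\lambda_s=O(r)$. The remaining contributions are $ds\w\partial_s\beta$ and the interpolation, which have the same size.

For $r\geq2\sqrt t$ we have the second primitive $Q(\alpha)=O(t^6r^{-5})$. By \eq{homotopy} and Stokes' Theorem, $G^*\lambda'$ and $\alpha+Q(\alpha)$ have the same period on a linking sphere. Since $\alpha$ has period $t^3$, the closed form $e_0-Q(\alpha)$ has period zero. On $2\sqrt t\leq r\leq4\sqrt t$ it therefore has a primitive of size $O(t^3)$, obtained by Hodge theory on the spheres followed by integration in $r$. Cutting off this primitive joins $e_0$ to $Q(\alpha)$, and defines $e$. Thus $e=O(t^3r^{-1})$ for $r\leq4\sqrt t$ and $e=O(t^6r^{-5})$ beyond. Integration against $r^2dr$ gives \eq{neckest}.
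\end{proof}

\subsection{An auxiliary closed 4-fold}

For a loop $\gamma$ in an oriented Euclidean 4-plane, bounding a chain $D$, its \emph{moment} is the linear functional $\eta\mapsto\int_D\eta$ on constant anti-self-dual forms.

\begin{prop}\label{helper}
There are a closed nonsingular coassociative 4-fold $S$ in $T^7$, a small embedded ball in $S$, and an affine coassociative plane $\Pi$ meeting this ball transversely in a circle $\gamma_0$ whose moment in $\Pi$ is nonzero.
\end{prop}

\begin{proof}
Approximate the planes $e^{ij\pi/3}\R^3$, $j\in\Z/3$, by rational special Lagrangian planes. Their products with $\R$ give three coassociative tori $N_j$. After translating these, choose three disjoint circles, one in each $N_j\cap N_{j+1}$. Along it $N_j$ plays the role of $X_-$ and $N_{j+1}$ that of $X_+$. Each torus thus contains two parallel, oppositely oriented circles, and Lemma \ref{fluxlem} applies.

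Apply Proposition \ref{neckprop} to $t^3\alpha_\gamma$ at all three circles. Then apply Proposition \ref{perturb} at scale $ct$, with $\chi=1$ and $\eta=Ct^{1/4}$. We obtain closed coassociative 4-folds which, dilated by $t^{-1}$ about a point of a circle, have a part converging smoothly to some $\R\times\Lambda$. If $E$ is tangent to the waist of $\Lambda$, then $\nu_E$ is normal to this ellipsoid within its associative plane. So $\langle\II,\nu_E\rangle$ is definite on $E$. For small $t$ we therefore have a closed $S$ and a tangent 2-plane $E$ with the same property.

Let the tangent plane of $S$ there be $E\oplus\mathcal L_1$, and write $\H_E=\mathcal L_1\oplus\mathcal L_2$. Locally $S$ is a graph over $E\oplus\mathcal L_1$. Let $h$ be its $\nu_E$ component. The plane $\Pi=(E\oplus\mathcal L_2)+c'\nu_E$ meets this graph over the level set $\{h|_E=c'\}$. For small $c'$ of the right sign this is a circle, and the intersection is transverse. Its projection to $E$ encloses area comparable to $|c'|$, while its $\mathcal L_2$ component is $O(|c'|)$. Its moment is therefore nonzero on ${\rm vol}_E-{\rm vol}_{\mathcal L_2}$.
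\end{proof}

\section{Correcting approximate solutions}\label{correct}

From now on we fix a finite set $Z\subseteq T^7$, which will be the image of the singular points.

\begin{dfn}\label{deltadfn}
An immersion $F:N\to T^7\setminus Z$ with $F^*(*\varphi)>0$ is \emph{$\delta$-coassociative} if $F^*\varphi=d\psi_0$ and there is a 1-Lipschitz function $\ell:N\to[0,1]$, compactly supported in the interior of $N$ and positive on $\supp\psi_0$, such that
\begin{equation}\label{deltaeq}
\ell\leq\dist(F,Z),\qquad\ell^{1+j}|\nabla^j\II|\leq1,\qquad\ell^j|\nabla^j\psi_0|\leq\delta\ell\qquad(0\leq j\leq10).
\end{equation}
We call $\supp\ell$ the \emph{error set}.
\end{dfn}

It is the primitive $\psi_0$, and not only $F^*\varphi$, which must be small at the local scale. Errors with disjoint error sets can be combined without increasing $\delta$.

\begin{thm}\label{correctthm}
Let $P\subseteq{\rm int}\,X$ be domains with rate $\mu$ and the same singular points, whose image is $Z$. Given an integer $m$ and $\epsilon>0$ there is $\delta>0$ with the following property. Suppose $F:N\to T^7$ is obtained by attaching to $X$, along its whole boundary, a compact nonsingular 4-manifold, so that $N$ has no boundary. Suppose that $\hat N$ is $\delta$-coassociative with error set disjoint from $X$. Then there is a closed CS coassociative 4-fold $F':N'\to T^7$, with $P\subseteq N'$ and no singular points other than those of $P$, such that
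\begin{equation}\label{close}
|\nabla^j(F'-F)|\leq\epsilon\rho^{\mu-j}\quad\text{on $\hat P$, for $j\leq m$.}
\end{equation}
\end{thm}

The proof occupies this section. We choose constants $\epsilon_0$, $M$, $\theta$, $t$ and $\delta$, in that order. \emph{None of them depends on $N$.}

\subsection{Placing the necks}

Fix domains $P\Subset X_1\Subset X_2\Subset X_3\Subset X$. Add to $\ell$ a fixed 1-Lipschitz function supported in $X$, positive in the interior of $\hat X$, comparable to $\rho$ near the singular points, and satisfying \eq{deltaeq}. Outside $X_3$ replace $\ell$ by its maximum with a sufficiently small positive constant. Then $\ell>0$ on $\hat N$, \eq{deltaeq} still holds, and $\ell|_{X_3}$ is independent of $N$. Put $\sigma=\theta\ell$. At scale $\sigma$ the immersion is within $O(\theta+\delta)$ of a coassociative plane.

Choose a maximal set of points $y_j\notin X_1$ with the balls $B(y_j,\sigma_j/3)$ disjoint, where $\sigma_j=\sigma(y_j)$. The \emph{cells} $B(y_j,\sigma_j)$ support functions $\chi_j$, uniformly bounded with their derivatives at scale $\sigma_j$, with $\sum\chi_j=1$ on $N\setminus X_1$.

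Let $\tilde S$ be the pull-back to $\R^7$ of the 4-fold in Proposition \ref{helper}, translated so that $\gamma_0$ lies in the unit ball of $\Pi\ni0$. Fix a finite $\epsilon_0$-dense set of rational matrices $g\in\GG$. If the integer $n$ is divisible by all their denominators, then $x+n^{-1}g\tilde S$ is $\Z^7$-invariant. It therefore defines a closed coassociative 4-fold in $T^7$. The image of $\tilde S$ is a closed periodic set of measure zero. So, by moving $x$ by at most $\epsilon_0/n$, we can keep this 4-fold at distance at least $c/n$ from $Z$.

In each $B(y_j,\sigma_j/3)$ take four disjoint balls of radius $20/n$, where $n\sigma_j\in[1000,2000]$. For each of them choose a 4-fold as above, with $x$ near the centre of the ball and $g\Pi$ near its tangent plane. Since $\SO(4)$ acts transitively on directions in $\Lambda^2_-$, we can arrange that the four moments of the circles $g\gamma_0$ point near the vertices of a regular tetrahedron.

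Index all these balls by $k$, and call the associated closed 4-folds $S_k$. When working near the $k$th ball we dilate by $n$, and write $B_r$ or $B_r^k$ for the concentric ball of radius $r$ in $N$. The norms used below are invariant under this change of units.

Apply Proposition \ref{perturb} on each $B_{20}$ with $e=\psi_0$ and $\chi=1$ on $B_9$, and deform $F$ by $u(\chi\alpha)$. The new primitive is closed on $B_9$, so we may subtract the differential of a cut-off 1-form to make it vanish on $B_8$. Thus we may assume that $\psi_0=0$ on every $B_8^k$. The cost is that \eq{deltaeq} now holds only for $j\leq3$ and up to constant factors, with $\delta$ multiplied by a constant depending on $\theta$.

For $\epsilon_0$, $\theta$ and $\delta$ small, $S_k$ meets $B_1^k$ in a circle $\gamma_k$ close to the model, with uniform transversality. All other intersections are ignored. Orient the two copies of $\gamma_k$ as in $\S$\ref{necks}. Each bounds in a ball, so Lemma \ref{fluxlem} gives forms $\alpha_k$ on $B_8\setminus\gamma_k$ and $\alpha_k^S$ on $S_k\setminus\gamma_k$, with uniform bounds.

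Let $\zeta_k$ be a cut-off function equal to $1$ on $B_5$ and supported in $B_6$. On $B_7\setminus B_4$ write $\alpha_k=d\beta_k$, and put $\kappa_k=-d\zeta_k\w\beta_k$. Then $\kappa_k$ is smooth, is supported in $\overline{B_6}\setminus B_5$, and
\begin{equation}\label{kappa}
d(\zeta_k\alpha_k)=d\kappa_k\quad\text{away from $\gamma_k$}.
\end{equation}
If $\gamma_k=\partial D$ and $\eta$ is closed, Stokes' Theorem gives $\int(\zeta_k\alpha_k-\kappa_k)\w\eta=\pm\int_D\eta$, with a universal sign. Take $\eta$ constant and anti-self-dual in normal coordinates at $y_j$. The term containing $\alpha_k$ is then $O(\theta)$. Hence, in these coordinates, \emph{the four vectors $\int\kappa_k^-$ of a cell are close to the vertices of a regular tetrahedron centred at $0$.}

\subsection{The linear problem}

Attach a second copy of $X$ to $X$ along the boundary and extend the metric of $X_3$. On this compact manifold with conical singularities, the elliptic operator
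$$d^-\oplus d^*:C^{1,a}_{\mu'+1}(\Lambda^1)\to C^{0,a}_{\mu'}(\Lambda^2_-\oplus\Lambda^0)$$
between weighted H\"older spaces is Fredholm for $\mu'$ outside a discrete set \cite{LM,Marshall}. Here a subscript $\mu'$ indicates growth $\rho^{\mu'}$. Fix such a $\mu'\geq\mu$. Every component of $\hat X$ has boundary. So, by unique continuation, no nonzero solution of the adjoint equation vanishes outside $X_3$. The image therefore has a complement consisting of smooth forms supported outside $X_3$. Consequently $d^-\beta=\psi^-$ can be solved on $X_3$ by a bounded linear operator.

With $w=\sigma\rho^{\mu'-1}$, define norms on $\hat N$ by
$$\|\psi\|=\sup w^{-1}[\psi]_\sigma,\qquad\|\alpha\|_1=\sup w^{-1}|\alpha|_{1,\sigma}.$$
We give bounded sets the topology of locally uniform convergence. Closed balls are then compact.

\begin{prop}\label{linear}
If $\theta$ is small, then to each $\psi$ with $\|\psi\|<\infty$ one can assign a self-dual form $\alpha$ and numbers $p_k\geq0$, continuously on bounded sets, so that
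$$d\Big(\alpha+\sum p_k\kappa_k+\psi\Big)=0,\qquad\|\alpha\|_1+\max p_k\leq C\|\psi\|.$$
The constant $C$ is independent of $N$.
\end{prop}

\begin{proof}
By a \emph{step} we mean an assignment $\psi\mapsto(\alpha,p,\psi')$ satisfying these requirements, except that $d(\alpha+\sum p_k\kappa_k+\psi)=d\psi'$. Steps can be composed. It suffices to find one with $\|\psi'\|\leq\frac12\|\psi\|$, since we may then iterate it and sum.

Suppose first that $\psi$ vanishes on $X_1$ and $\|\psi\|\leq1$. Use the flat metric of normal coordinates at $y_j$, scaled so that $\sigma_j=1$. By the tetrahedron property, we can choose bounded $p_k\geq0$ for the four indices of this cell so that
$$\xi=\chi_j\psi+\sum p_k\kappa_k\quad\text{satisfies}\quad\int\xi^-=0.$$
We take them to be Lipschitz, positively homogeneous functions of $\int(\chi_j\psi)^-$.

Solve $d^-\beta=\xi^-$, $d^*\beta=0$ on $\R^4$ by convolution with the fundamental solution, which is homogeneous of degree $-3$. As $\xi^-$ has mean zero, $\beta=O(|x|^{-4})$ for $|x|\geq2$. The form $\xi-d\beta$ is self-dual with differential $d\xi$, so it is bounded in $C^{1,a}$. Let $\chi_M$ cut off between radii $M$ and $2M$, and put
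$$\xi'=\xi-d(\chi_M\beta)=\chi_M(\xi-d\beta)-d\chi_M\w\beta.$$
Now decompose with the metric of $N$, and set $\alpha_j=-\xi'^{+}$ and $\psi_j'=\xi'^{-}$. Then $d(\alpha_j+\xi)=d\psi_j'$, and
$$\|\alpha_j\|_1\leq C(M),\qquad\|\psi_j'\|\leq CM^{-5}+C(M)\theta.$$
If $M\theta$ is small, each point lies in at most $CM^4$ of the balls $B(y_j,3M\sigma_j)$. Summing over $j$ gives a step with $\|\psi'\|\leq CM^{-1}+C(M)\theta$. This is at most $\frac12$ if we choose $M$ large and then $\theta$ small. This \emph{local step} enlarges the support by a distance of at most $4M\theta$.

For general $\psi$, solve $d^-\beta=\psi^-$ on $X_3$. With $\chi$ equal to $1$ on $X_2$ and supported in the interior of $X_3$, put
$$\alpha=-\chi(\psi-d\beta),\qquad p=0,\qquad\psi'=(1-\chi)\psi-d\chi\w\beta.$$
This is a step, again by the interior estimate for $d$ on $\Lambda^2_+$, and $\psi'$ vanishes on $X_2$. It is continuous because the solution operator is also bounded for slightly smaller $a$ and $\mu'$. Comparing our norms with the fixed weighted norms on $X_3$ gives $\|\psi'\|\leq C\theta^{-3}\|\psi\|$, with $C$ independent of $\theta$. We can now perform at least $c/(M\theta)$ local steps before the support reaches $X_1$. Since $C\theta^{-3}2^{-c/(M\theta)}\leq\frac12$ for small $\theta$, the composite is the step we need.
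\end{proof}

\subsection{The nonlinear problem}

Constants may now depend on $\theta$. Let $\mathcal K$ be the compact convex set of $\psi$ with $\|\psi\|\leq t^3$ which vanish on every $B_3^k$. For $\psi\in\mathcal K$, apply Proposition \ref{linear} to $\psi+t^3\sum\kappa_k$, and put $q_k=t^3+p_k$. Then
$$t^3\leq q_k\leq Ct^3,\qquad\|\alpha\|_1\leq Ct^3.$$
The lower bound is essential, because Lawlor necks have positive flux. Define
$$\tilde\alpha=\alpha+\sum q_k\zeta_k\alpha_k\ \text{ on $\hat N$},\qquad\tilde\alpha=q_k\alpha_k^S\ \text{ on $S_k$}.$$
By \eq{kappa}, $d\tilde\alpha=-d\psi$ away from the circles. On each $B_3$ the form $\alpha$ is closed, so its derivatives are $O(t^3)$ on $B_2$. Proposition \ref{neckprop} therefore applies at each $\gamma_k$, with parameter $q_k^{1/3}$.

Let $N'$ be the result of joining all the $S_k$ to $N$. We obtain an immersion $G$ of $\hat N'$ with
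$$G^*\varphi=d(\psi_0-\psi+e),$$
where $e=Q(\tilde\alpha)$ away from the necks. On $\hat N\setminus\bigcup B_2^k$, \eq{Qest} gives $\|e\|\leq C(\delta+t^3)t^3$. On $B_7^k\#S_k$ we have $\|e\|_{L^2}\leq Ct^{13/4}$ and $[e]_{ct}\leq Ct^2$. The volume of $S_k$ does not enter here, because $\alpha_k^S$ is uniformly bounded in $L^2$ and in $C^2$ away from $\gamma_k$.

We next remove $e$ from $B_3\#S_k$. Apply Proposition \ref{perturb} on $B_7\#S_k$, at scale $ct$, with $\chi=1$ on $B_4\#S_k$ and $\chi=0$ outside $B_5\#S_k$. For the smooth reference immersion use the same construction as for $G$, but with $\tilde\alpha$ cut off between $B_{3/2}$ and $B_2$. It differs from $G$ by $O(t^3)$ in $C^{1,a}$, so we may take $\eta=Ct^{1/4}$. Write $Q'$ for the corresponding nonlinear term. The solution $\alpha'$ has $\|\alpha'\|_{L^2}\leq Ct^{13/4}$, and its $C^{1,a}$ norm at unit scale on $\supp\chi\cap(B_7\setminus B_2)$ is at most $Ct^{1/4-a}$, which is small.

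On the shell $B_7\setminus B_2$ the geometry is bounded at unit scale and $e=O(t^6)$. Apply the interior Schauder estimate there to $d\alpha'=-d(\chi(e+Q'(\alpha')))$, absorbing the nonlinear term by \eq{Qest}. This improves the bound to
$$\|\alpha'\|_{C^{1,a}(B_6\setminus B_3)}\leq Ct^{13/4}.$$
Let $F'$ be obtained from $G$ by adding $u(\chi\alpha')$ for every $k$. Then $e$ is replaced by $e'=e+\chi\alpha'+Q'(\chi\alpha')$, which is closed on $B_4\#S_k$.

As $H^2(B_4\setminus B_3)=0$, we have $e'=d\beta'$ on that shell, where $\beta'$ depends linearly on $e'$ and is $O(t^{13/4})$ in $C^{0,a}$. Subtract from $e'$ the differential of $\beta'$ times a cut-off function equal to $1$ near $\partial B_3$ and $0$ near $\partial B_4$. Extend the result by zero over each $B_3^k$. This gives a form $\Psi(\psi)$ on $\hat N$ with
$$\|\Psi(\psi)\|\leq C(t^{13/4}+\delta).$$
Moreover $F'^*\varphi=0$ on each $B_3^k\#S_k$, and $F'^*\varphi=d(\psi_0-\psi+\Psi(\psi))$ elsewhere.

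Choose $t$ small, and then $\delta$ much smaller than $t^3$. Since $\|\psi_0\|\leq C\delta$, the map $\psi\mapsto\psi_0+\Psi(\psi)$ takes $\mathcal K$ to itself. It is continuous. Indeed, if $\psi$ converges in $\mathcal K$ then $q$, $\alpha$, $G$ and $e$ converge. The forms $\alpha'$ then converge too, by their uniform bounds and the uniqueness in Proposition \ref{perturb}.

The Schauder--Tychonoff Theorem gives a fixed point, for which $F'$ is coassociative and hence smooth. On $\hat P$ we have $F'=F+u\alpha$ with $\|\alpha\|_1\leq Ct^3$. Interior estimates at scale $\rho$ give $|\nabla^j(F'-F)|\leq C_jt^3\rho^{\mu'-j}$ for all $j$. So \eq{close} holds for small $t$, and the cones are unchanged. Finally, every point of $\hat N$ and of the $S_k$ has moved by at most $Ct$ times its distance from $Z$, and the same bound holds for the necks. This gives condition (c) of Definition \ref{csdfn}, and Theorem \ref{correctthm} is proved.\hfill$\square$

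\section{Extending nonsingular domains}\label{extend}

\begin{prop}\label{extendprop}
Let $F:A\to T^7\setminus Z$ be a coassociative immersion of a manifold without boundary, let $W\subseteq A$ be a compact 4-dimensional submanifold with boundary, and let $\delta>0$. Then a neighbourhood of $W$ is an open subset of a closed $\delta$-coassociative 4-fold, and is disjoint from its error set.
\end{prop}

\begin{proof}
Say that a compact subset of $A$ \emph{extends} if the conclusion holds for it.

\smallskip\noindent\emph{Points extend.} Given a point and a small $r$, choose a closed flat coassociative torus which avoids $Z$, passes within $r^2$ of the point, and makes an angle less than $r$ with the tangent plane. Over a ball of radius $4r$ in the torus, $A$ is the graph of a field $v$ with $|\nabla^jv|\leq C_jr^{2-j}$. Deform the torus by $v$, cut off between radii $2r$ and $3r$. The primitive in \eq{homotopy} obeys the same bounds and is closed on the ball of radius $2r$. So it can be changed by an exact form to vanish on the ball of radius $r$. Take $\ell$ to be $c$ times the distance to the complement of the shell with radii $r/2$ and $4r$. The result is $Cr$-coassociative.

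\smallskip\noindent\emph{Adding a handle.} A fine triangulation gives a handle decomposition of $W$ in which each handle extends. Suppose that the union $W'$ of the earlier handles extends, to $N_1$, and that the next handle $D^j\times D^{4-j}$ extends, to $N_2$. If $j=0$ we take $N_1\sqcup N_2$.

Otherwise let $\Delta\cong\mathcal S^{j-1}\times D^{4-j}$ be the attaching region, pushed slightly into the handle and enlarged slightly so that its boundary lies outside the handle and $W'$. The components of $\partial\Delta$ are spheres or tori. By attaching a small 1-handle to $\Delta$ along each sphere, we make them all tori. A neighbourhood of $\Delta$ in $A$ lies in both $N_1$ and $N_2$, away from their error sets.

Cut $N_1$ and $N_2$ along $\Delta$ and reglue them crosswise. The result is a closed oriented 4-manifold containing a neighbourhood of the union of $W'$ and the handle. Its map $G_0$ to $T^7$ is an immersion except along the components $\Sigma$ of $\partial\Delta$, where it is a branched double cover of $A$. It remains to remove the branching, within a thin tube about each $\Sigma$.

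\smallskip\noindent\emph{Removing the branching.} Put $E=T\Sigma$ and write $\H_E=\mathcal L_1\oplus\mathcal L_2$, where $\mathcal L_1$ is the normal bundle of $\Sigma$ in $A$. The direction into $\Delta$ gives a unit section $n_1$ of $\mathcal L_1$. The form $\Omega$ trivialises $E\otimes\mathcal L_1\otimes\mathcal L_2$, and $E$ is trivial because $\Sigma$ is a torus. Hence $\mathcal L_2$ also has a unit section $n_2$. In coordinates $(x,\zeta)\in\Sigma\times\C$ we have $G_0=F(\exp_x(\zeta^2n_1))$. Define
$$G=G_0+v,\qquad v=\varepsilon\chi\zeta n_2.$$
Here $\chi$ is a fixed cut-off function of $|\zeta|^2/(R\varepsilon^2)$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $\vartheta$ be the complex 1-form $\Omega(n_2,n_1,\cdot\,)$ on $\Sigma$. By \eq{homotopy}, $G^*\varphi$ has the primitive
$$\psi_0=J_{G_0}(v)+H_{G_0}(v)-d\Re\big(\tfrac23\varepsilon\chi\zeta^3\vartheta\big),$$
which is supported in the tube.

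Fix $R$, replace $\zeta$ by $\varepsilon\zeta$, dilate by $\varepsilon^{-2}$ about any point of $\Sigma$, and let $\varepsilon\to0$. Then $G$ converges smoothly, uniformly in the point, to the immersed product $E\times\{(\zeta^2,\chi\zeta)\}\subseteq E\oplus\H_E$. In the limit $H=0$ and $J=\Re(2\chi\zeta^2d\zeta\w\vartheta)$. So $\psi_0$ converges to
$$-\Re\big(\tfrac23\zeta^3d\chi\w\vartheta\big).$$
This is supported where $R\leq|\zeta|^2\leq2R$, and has size $O(R^{1/2})$ at scale $R$. In the dilated picture take
$$\ell=c\max\big(0,\min(1+|\zeta|^2,\,3R-|\zeta|^2)\big).$$
For an absolute constant $c$, the limit satisfies the last two inequalities of \eq{deltaeq} with $CR^{-1/2}$ in place of $\delta$. So $G$ is $\delta$-coassociative if $R$ is large and then $\varepsilon$ is small. The new error set lies in an arbitrarily thin tube about $\Sigma$. It thus misses the old error sets, $W'$ and the handle, which completes the induction.
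\end{proof}

\section{Cobordisms of collars}\label{cobord}

\subsection{Elementary equivalences}

\begin{dfn}
A \emph{collar} on a closed 3-manifold $L$ is the germ along $L\times\{0\}$ of a coassociative immersion $c:L\times\R\to T^7\setminus Z$. It orients $L$. A \emph{$\delta$-cobordism} from $c$ to $c'$ is a compact $\delta$-coassociative 4-fold which near its boundary consists of the positive half of $c$ and the negative half of $c'$. We write $c\sim c'$ if, for every $\delta>0$, there are $\delta$-cobordisms in both directions. A collar is \emph{exact} if it lifts to $\R^7$ and $c^*\lambda$ is exact.
\end{dfn}

Cobordisms compose, so $\sim$ is transitive, and it is compatible with disjoint unions. Below, all maps to $\R^7$ are composed with the projection to $T^7$ and are to avoid $Z$.

An immersion of a closed oriented 3-manifold in a coassociative 4-fold $A$ defines a collar. If $A$ is parallelized, it also defines a class in the stably framed bordism group $\Omega_3^{\rm fr}(A)$. By Hirsch's theorem \cite{Hirsch}, every class arises in this way, and two immersions have the same class exactly when they are joined by an oriented cobordism immersed in $A\times[0,1]$; compare \cite{Wells}.

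\begin{lem}\label{moves}
We have $c_0\sim c_1$ in each of the following cases.
\begin{itemize}
\item[{\rm(a)}] There is a coassociative cobordism from $c_0$ to $c_1$.
\item[{\rm(b)}] They are joined by a path of coassociative immersions $c_\tau:L\times[-1,1]\to\R^7$, continuous in $C^\infty$, along which $[c_\tau^*\lambda]$ is constant.
\item[{\rm(c)}] They are given by immersions in a parallelized coassociative 4-fold $A\to\R^7$ with the same class in $\Omega_3^{\rm fr}(A)$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Extend the cobordism $W$ to a closed 4-fold $N$ by Proposition \ref{extendprop}. Then $N\setminus{\rm int}\,W$ is a $\delta$-cobordism in the reverse direction.

(b) Fix $\delta$, and take $\tau'$ near $\tau$. On $L\times[0,\frac12]$ interpolate from $c_\tau$ to $c_{\tau'}$ with a fixed cut-off function. The primitive in \eq{homotopy} tends to zero as $\tau'\to\tau$ and vanishes near $L\times\{0\}$. Near $L\times\{\frac12\}$ it is exact, by the hypothesis on $\lambda$, so it can be cut off there. We get a $\delta$-cobordism from $c_\tau$ to the germ of $c_{\tau'}$ at $\frac12$, and (a) returns us to its germ at $0$. The argument is symmetric in $\tau$ and $\tau'$, and the path is compact.

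(c) Let $(f,\tau):V\to A\times[0,1]$ be an immersed cobordism, with $\tau$ a Morse function with distinct critical values. Between critical values the level sets move by a regular homotopy in $A$, so (b) applies. Let $\tau_0$ be a critical value and $(n,n')\in TA\oplus\R$ the unit normal of $V$. Consider
$$f'=\exp_f\big(b(\tau-\tau_0)n\big):V\to A$$
for a constant $b$. Along the level $\tau_0$ its Jacobian is $n'-b|n|^2$, up to a universal sign. On that level $n$ vanishes only at the critical point, where $n'=\pm1$. So for $b$ large and of the opposite sign, the Jacobian is nowhere zero and has constant sign. Then $f'$ immerses a thin slab $\{|\tau-\tau_0|\leq\varepsilon\}$ in $A$. Its restrictions to the two boundaries are regularly homotopic to those of $f$, by decreasing $b$ to $0$, because $f$ is isometric on level sets and $b\varepsilon$ is small. The slab is a coassociative cobordism in one direction or the other, and (a) applies.
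\end{proof}

\subsection{Surface bundles}

Fix an oriented trivialisation of $TL$. Applying the Gram--Schmidt process to the derivative of a collar along $L$ gives its \emph{frame}, a map $L\to\GG$.

\begin{prop}\label{spiral}
Let $\pi:L\to\R/\Z$ be a bundle of closed connected oriented surfaces. Two exact collars $c_0,c_1$ on $L$ which induce the same orientation and have homotopic frames are equivalent.
\end{prop}

The idea is to wind $L$ many times round thin tubes about its fibres. The fibres can then be moved almost freely.

\begin{proof}
\emph{Moving the fibres.} Join the immersions $f_i=c_i|_L$ by a generic smooth homotopy $f_\tau:L\to\R^7$. It immerses each fibre $\Sigma$, since failure has codimension $6$ and $\dim(L\times[0,1])=4$. Let $E$ denote the image of $T\Sigma$.

For $i=0,1$ let $h_i\in\H_E$ be the unit normal to $E$ in $df_i(TL)$ along which $\pi$ increases. The Stiefel manifold of 2-frames in $\R^7$ is 4-connected. So the homotopy of frames can be deformed, relative to its ends, to agree with $df_\tau$ on $T\Sigma$. It then supplies unit sections $h_\tau$ of $\H_E$ joining $h_0$ to $h_1$.

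We also arrange that $\int_\Sigma f_\tau^*\lambda=0$ for all fibres and all $\tau$. This holds for $\tau=0,1$. Choose a section of $\pi$ and a function $\chi\geq0$, positive on the section and supported very near it. On each fibre let $\nu$ be the constant vector equal to $\nu_E$ at the section. Then $f_\tau+b\chi\nu$ immerses the fibre for every real $b$. By \eq{homotopy} its period differs from that of $f_\tau$ by $b\int_\Sigma\chi f_\tau^*(\nu\cdot\varphi)$, and this integral is positive. So a unique $b$, depending smoothly on the fibre and on $\tau$, makes the period zero. Carry $h_\tau$ along this deformation. A generic path of translations, vanishing at $\tau=0,1$, makes the family avoid $Z$.

\smallskip\noindent\emph{Thickening the fibres.} Let $D\subseteq\C$ be a small disc. Choose a smooth family
$$\Phi_\tau:L\times D\to\R^7,\qquad\Phi_\tau(x,z)=f_\tau(x)+zh_\tau(x)+O(|z|^2),$$
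with $\Phi_i$ factoring through $c_i$ for $i=0,1$. The planes $E\oplus\C h_\tau$ are coassociative, so $\Phi_\tau^*\varphi=O(|z|)$ on each $\Sigma\times D$. We improve this to $O(|z|^6)$.

Suppose that its leading term $e$ is homogeneous of degree $j\geq1$ in $z$. Then $d_ze=0$, where $d_z$ differentiates only in $z$. Adding a field $v$, normal to $E\oplus\C h_\tau$ and homogeneous of degree $j+1$, changes $e$ by $d_zJ(v)$. If $w$ is a unitary coordinate on $E$, then $J(v)$ is an arbitrary form
$$p\,({\rm vol}_E+{\rm vol}_\C)+\Re(p'\,dz\w dw),$$
where $p$ is a real and $p'$ a complex polynomial of degree $j+1$ in $z,\bar z$. As $d_ze=0$, a unique $p$ cancels the part of $e$ divisible by ${\rm vol}_E$. The rest is cancelled by prescribing $\partial p'/\partial\bar z$. Requiring $\bar z$ to divide $p'$ makes $v$ unique. It is therefore smooth in all variables, and zero for $\tau=0,1$. Five such corrections suffice.

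Since the periods vanish, there are 1-forms $\beta_\tau$ on $L$, smooth in $\tau$, with $d\beta_\tau=f_\tau^*\lambda$ on the fibres. By exactness we may take this to hold on all of $L$ for $\tau=0,1$. Combining this with the radial homotopy formula in $z$, we find forms $\psi_\tau$ on $L\times D$ which differ from $\Phi_\tau^*\lambda$ by exact forms, vanish for $\tau=0,1$, and satisfy
\begin{equation}\label{spiralpsi}
\psi_\tau=O(|z|^7)+d\pi\w O(1).
\end{equation}

\smallskip\noindent\emph{Winding.} Let $k$ be a large even integer, put $r=k^{-1/8}$, and let
$$Y=\{(x,z):r/2<|z|<4r,\ \arg z=k\pi(x)\}\cong L\times(r/2,4r),$$
where $\arg z$ is measured in $\R/\Z$. On $Y$ we have $d\pi=O(k^{-1}r^{-1})=O(r^7)$. So $\Phi_\tau|_Y$ is an immersion with bounded geometry at scale $cr$, and $\psi_\tau=O(r^7)$ on $Y$ by \eq{spiralpsi}. The volume of $Y$ is $O(kr^2)=O(r^{-6})$. Hence $\|\psi_\tau\|_{L^2}=O(r^4)$.

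Extend the metric of $Y$ to $X=L\times\R$, with fixed cylindrical ends and continuously in $\tau$. By \cite[Proposition 4.9]{APS}, the space of $L^2$ harmonic 2-forms on $X$ is isomorphic to the image of $H^2_{\rm cs}(X)\to H^2(X)$, which is zero. Apply Proposition \ref{perturb} with $e=\psi_\tau$, $\eta=O(r)$ and $\chi=1$ for $r\leq|z|\leq3r$. By Lemma \ref{Tlem}, $\psi_\tau+\alpha+Q(\alpha)$ is exact there. We thus obtain a continuous path of exact collars $c'_\tau$ along $|z|=2r$, and $\alpha=0$ for $\tau=0,1$. We choose their positive side so that they induce the given orientation on $L$. By Lemma \ref{moves}(b), $c_0'\sim c_1'$.

For $i=0,1$, the collar $c'_i$ is an immersion of $L$ in the 4-fold $c_i$, homotopic to $f_i$. Its derivative is homotopic to $df_i$ followed by rotation of $\C h_i$ through $k\pi(x)$ full turns. As $k$ is even, this loop of rotations is contractible in the rotation group of the trivial bundle $\C h_i\oplus\R$. So the two immersions have the same stable framing, and $c_i'\sim c_i$ by Lemma \ref{moves}(c).
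\end{proof}

\subsection{Links}

\begin{prop}\label{links}
Let $c$ be the collar cut out of a CS coassociative 4-fold, near a singular point, by a sufficiently small sphere about that point. Then $c\sim\emptyset$.
\end{prop}

\begin{proof}
We may treat each component $L$ separately. Let $A\cong L\times\R$ be its neighbourhood in the 4-fold, parallelized by a trivialisation of $TL$. The periods of $\lambda$ on $L$ are independent of the radius and tend to zero with it. So $\lambda$ is exact on $A$.

Harer \cite{Harer} proved that every element of the commutator subgroup of the fundamental group of a closed oriented 3-manifold is represented by a fibred knot. Take a null-homotopic fibred knot in $L$. Surgery on it, with the framing given by a page, produces a surface bundle $L'$. The inclusion $L\to A$ extends over the trace of the surgery because the knot is null-homotopic. The stable framing extends because the page is a spin null-bordism of the knot. So there is an immersion of $L'$ in $A$ in the class of $L$ in $\Omega_3^{\rm fr}(A)$. Its collar $c_0$ is exact, and $c\sim c_0$ by Lemma \ref{moves}(c).

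The group $\GG$ is 2-connected, with $\pi_3(\GG)\cong\pi_3(\SO(7))\cong\Z$. The two $\SU(2)$ factors of $\SO(4)$ each give the generator $1$ of the stable group $\pi_3(\SO)$ through their actions on $\R^4$. Through their actions on $\R^7=\R^4\oplus\Lambda^2_+$ they give $1$ and $3$ in $\pi_3(\GG)$. Hence $\pi_3(\SO(4))\to\pi_3(\GG)$ is onto, and its kernel maps onto $2\pi_3(\SO)$.

The frame of $c_0$ is therefore homotopic to a map into $\SO(4)$. By Hirsch's theorem that map comes from an immersion of $L'$ in an affine coassociative $\R^4$, which we choose to avoid $Z$. Its collar $c_1$ is exact, so $c_0\sim c_1$ by Proposition \ref{spiral}. Now $\Omega_3^{\rm fr}(\R^4)=\Z/24$ is generated by the image of $\pi_3(\SO)$. By altering the map into $\SO(4)$ on a ball, using the kernel above, we can change $[c_1]$ by any even class. If $[c_1]$ is even we can thus make it zero, and then $c_1\sim\emptyset$ by Lemma \ref{moves}(c).

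To see that $[c_1]$ is even we use the embeddedness of the link. The derivative of any collar is a monomorphism $TL\oplus\R\to\R^7$. As $\mathcal S^6$ is 5-connected, it can be deformed, uniquely up to homotopy, to send the generator of $\R$ to the last basis vector and $TL$ into $\R^6$. It thus determines a regular homotopy class of immersions $L\to\R^6$. Let $\Delta\in\Z/2$ count the double points of a generic one.

The invariant $\Delta$ depends only on the homotopy class of the frame. The same construction turns a cobordism immersed in $A\times[0,1]$ into one immersed in $\R^6\times[0,1]$, whose double points form a compact 1-manifold. So $\Delta$ is a homomorphism on $\Omega_3^{\rm fr}(A)$, and likewise on $\Omega_3^{\rm fr}(\R^4)$. Consequently $\Delta(c_1)=\Delta(c_0)=\Delta(c)$.

Now $L$ is embedded in a round 6-sphere, to which $c$ is transverse. Deleting a point of the sphere and flattening the rest shows that $\Delta(c)=0$. On the other hand, $\pi_3(\SO(4))\to\pi_3(\SO(7)/\SO(3))$ is onto. So immersions of $\mathcal S^3$ in $\R^4$ yield every regular homotopy class in $\R^6$, including Whitney's immersion with one double point. Thus $\Delta:\Z/24\to\Z/2$ is onto, and $[c_1]$ is even.
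\end{proof}

\section{The approximation theorem}

\begin{thm}\label{main}
Let $F:P\to T^7$ be a domain with rate $\mu$, in the sense of Definition \ref{csdfn}. For every integer $m$ and $\epsilon>0$ there is a closed CS coassociative 4-fold $F':N'\to T^7$, with $P\subseteq N'$, such that:
\begin{itemize}
\item[{\rm(a)}] the singular points of $N'$ are exactly those of $P$, with the same positions and cones;
\item[{\rm(b)}] $|\nabla^j(F'-F)|\leq\epsilon\rho^{\mu-j}$ on $\hat P$ for $j\leq m$.
\end{itemize}
In particular, $N'$ is nonsingular if $P$ is. It can be taken connected if $P$ is connected.
\end{thm}

\begin{proof}
Enlarge $P$ slightly to a domain $X$ with the same singular points, and let $Z$ be their image. Let $\delta$ be given by Theorem \ref{correctthm}. Deleting small neighbourhoods of the singular points from $X$ leaves a coassociative cobordism from the links to the collar along $\partial X$. By Lemma \ref{moves}(a) and Proposition \ref{links}, that collar is equivalent to $\emptyset$. So there is a $\delta$-cobordism from it to $\emptyset$. Attach this to $X$ and apply Theorem \ref{correctthm}. Finally, discard the components which do not meet $P$.
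\end{proof}

\begin{proof}[Proof of Theorem \ref{cones}]
Let $P$ be the disjoint union of the cones $C_i$, truncated at a small radius and translated to the points $x_i$. This is a domain, so Theorem \ref{main} applies.
\end{proof}

\begin{note}[Remark]
The integral current defined by $N'$ is calibrated by $*\varphi$, so it minimizes mass in its homology class for the flat metric. Each $x_i$ with $C_i$ not a plane is an isolated singular point of this current, with tangent cone $C_i$ of multiplicity one. This applies to the Lawson--Osserman cone, which is coassociative by \cite{HarLaw}. No cone is required to have an asymptotically conical smoothing.
\end{note}

\end{document}
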